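\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\avg}{avg}
\title{Two-Sided Bounds for the Nodal Measure of Clamped Plate\\
Eigenfunctions in Nonsmooth Domains}
\author{Claude}
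\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a real Dirichlet eigenfunction of $(-\Delta)^m$ with eigenvalue
$\lambda$; the case $m=2$ is the clamped plate. We show that the nodal measure
of $u$ is comparable to $\lambda^{1/(2m)}$, for large $\lambda$, on every
bounded $C^1$ domain and on every domain with small local Lipschitz constant.
For the plate, the upper bound was known on $C^\infty$ domains, and the lower
bound appears to be new even on analytic ones. In the plane the lower bound
holds on all Lipschitz domains, and the upper bound on all convex or piecewise
$C^1$ Lipschitz domains. For any modulus of continuity weaker than Lipschitz,
there are star-shaped planar domains on which every clamped eigenfunction has
infinite nodal length.

The main tool is a boundary Carleman estimate that does not require flattening
the boundary. It follows from a weight singular at the boundary and a Liouville
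theorem in a half-space.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected open set and let
$m\ge1$. This paper concerns the nodal sets $Z_u=\{x\in\Omega:u(x)=0\}$ of
nonzero real solutions of
\begin{equation}\label{eq:problem}
 (-\Delta)^mu=\lambda u\quad\text{in }\Omega,\qquad u\in H^m_0(\Omega).
\end{equation}
For $m=2$ this is the clamped plate problem.

Yau conjectured that the nodal measure of a Laplace eigenfunction on a closed
manifold is comparable to $\sqrt\lambda$. This is a theorem of Donnelly and
Fefferman \cite{DF} for analytic metrics. For smooth metrics Logunov obtained
the lower bound \cite{LogL} and a polynomial upper bound \cite{LogU}, and
counterexamples to the conjectured upper bound are reported in \cite{OAI}.

For the Dirichlet Laplacian on a Euclidean domain, Logunov, Malinnikova,
Nadirashvili and Nazarov \cite{LMNN} proved the upper bound $C\sqrt\lambda$
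when the boundary is $C^1$ or has small Lipschitz constant. It was extended to
quasiconvex domains in \cite{ZZ} and to polytopes in \cite{CZ}. These arguments
rest on the monotonicity of the frequency of harmonic functions and on the
maximum principle.

For $m\ge2$ the optimal upper bound was first obtained for analytic boundaries,
by Kukavica \cite{Kuk} and by Lin and Zhu \cite{LZ}. Tian and Yang \cite{TY}
treated certain piecewise analytic plates. The work closest to ours is that of
Liu, Tian and Yang \cite{LTY}, who proved
$\HH^{n-1}(Z_u)\le C\lambda^{1/4}$ for the clamped plate on $C^\infty$ domains.
Liu and Tian \cite{LT} then allowed additional boundary components with Navier
conditions. Earlier Carleman and doubling estimates at a smooth clamped boundary
are in \cite{LRR,MRV}.

We know of no matching lower bound for $m\ge2$. The usual proof starts from the
density of the nodal set at the scale of the wavelength, but Enciso and
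Greilhuber \cite{EG} showed that plate eigenfunctions of high frequency can
have macroscopic regions without zeros. Kuperman, Lin and Mangoubi \cite{KLM}
proved on $C^4$ domains that a plate eigenfunction is exponentially close, in
the interior, to a solution of the Helmholtz equation. This does not by itself
produce zeros, since the eigenfunction may be exponentially small there too.

We call $\Omega$ \emph{$\tau$-flat at} $p\in\partial\Omega$ if, after a rigid
motion, it coincides near $p$ with $\{x_n>g(x')\}$ for some $g$ with
$\Lip g\le\tau$. A $C^1$ domain is $\tau$-flat at every boundary point for
every $\tau>0$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is $\tau_0=\tau_0(n,m)>0$ with the following property. If $\Omega$ is
$\tau_0$-flat at every boundary point, then there are $c,C,\lambda_0>0$,
depending on $\Omega$ and $m$, such that every nonzero real solution of
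\eqref{eq:problem} satisfies
\begin{align}
 \HH^{n-1}(Z_u)&\le C\lambda^{1/(2m)},\label{eq:upper}\\
 \HH^{n-1}(Z_u)&\ge c\lambda^{1/(2m)}\qquad\text{if }\lambda\ge\lambda_0.
 \label{eq:lower}
\end{align}
\end{theorem}

In the plane the smallness assumption can be relaxed.

\begin{theorem}\label{thm:plane}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and let $m\ge1$. Then
\eqref{eq:lower} holds. If the unit tangent of $\partial\Omega$ has one-sided
limits at every point, then \eqref{eq:upper} holds as well. In particular both
bounds hold on polygons and on convex domains.
\end{theorem}

The upper bound cannot be extended to any weaker modulus of continuity.

\begin{theorem}\label{thm:counter}
Let $\omega$ be a continuous increasing concave function with $\omega(0)=0$ and
$\omega(t)/t\to\infty$ as $t\to0$. There is a $2\pi$-periodic
$g:\R\to[1,2]$ with $|g(s)-g(t)|\le\omega(|s-t|)$ such that every nonzero real
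clamped plate eigenfunction of $\{re^{i\theta}:0\le r<g(\theta)\}$ satisfies
$\HH^1(Z_u)=\infty$.
\end{theorem}

We do not settle \eqref{eq:upper} on general Lipschitz domains, which to our
knowledge is open even for $m=1$, nor \eqref{eq:lower} on such domains when
$n\ge3$ and $m\ge2$.

Put $k=\lambda^{1/(2m)}$. The proof in \cite{LTY} factors the conjugated
operator in boundary normal coordinates and uses the traces of $\Delta u$ and
$\partial_\nu\Delta u$. Neither is available here. Instead we add to the
Carleman weight a multiple of $\log\rho$, where $\rho$ is a regularized
distance to the boundary. This term is almost concave, and it reduces the
estimate to a boundary layer one wavelength thick. The layer is then controlled
by compactness and a Liouville theorem. The result is a three-ball inequality
whose exponent is arbitrarily close to the one for harmonic functions.

For the upper bound we subdivide boundary cubes. Large doubling indices are
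reduced as in \cite{LogU,LMNN}, and the index is combined with the rescaled
frequency as in \cite{LTY}. Bounded indices need a new argument, since a
solution may behave like any of $x_n^m,\dots,x_n^{2m-1}$ and there is no
maximum principle. We use improvement of flatness and a minimal counterexample.
For the lower bound, the same Carleman estimate gives a ball in which the
Helmholtz part of $u$ dominates the rest, and there we run the averaging
argument of \cite{DF}.

Section~\ref{sec:reg} collects the preliminary estimates.
Sections~\ref{sec:car} and~\ref{sec:dbl} contain the Carleman and doubling
inequalities. The two halves of Theorem~\ref{thm:main} are proved in
Sections~\ref{sec:up} and~\ref{sec:low}, and the planar results in
Section~\ref{sec:plane}.

\section{Regularity and propagation}\label{sec:reg}

Write $d=n-1$, $B_r=B_r(0)$, $\|f\|_E=\|f\|_{L^2(E)}$ and
\[
 L_k=(-\Delta)^m-k^{2m}=(-1)^m\prod_{l=0}^{m-1}(\Delta+e^{2\pi il/m}k^2).
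\]
Eigenfunctions are extended by zero. All constants may depend on $n$ and $m$.

For a Lipschitz function $g$ on $\R^d$ put $\Omega_g=\{x_n>g(x')\}$. A
\emph{clamped solution} in an open set $G$, with graph $g$ and frequency
$k\ge0$, is a real $u\in H^m_{\rm loc}(G)$ that vanishes a.e.\ outside
$\Omega_g$ and solves $L_ku=0$ in $G\cap\Omega_g$. It is \emph{flat} if $g=0$.
For $\chi\in C_c^\infty(G)$ we have $\chi^{2m}u\in H_0^m(G\cap\Omega_g)$. This
test function gives the Caccioppoli inequality
$\|u\|_{H^m(G')}\le C\|u\|_G$ for $G'\Subset G$, with $C$ independent of $g$
and uniform for bounded $k$. Rellich's theorem yields the next statement.

\begin{lemma}\label{lem:compact}
Let $u_j$ be clamped solutions bounded in $L^2_{\rm loc}(G)$, with $g_j\to0$
locally uniformly and $k_j\to k$. Then a subsequence converges in
$L^2_{\rm loc}(G)$ to a flat solution of frequency $k$.
\end{lemma}

A flat solution $U$ is real analytic up to $\{x_n=0\}$, and each of its
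derivatives is locally bounded by its $L^2$ norm \cite{ADN,MN}. If $U\ne0$ is a
flat solution in a ball centered on this hyperplane, its \emph{order} is the
least $j$ with $\partial_n^jU(\cdot,0)\not\equiv0$. The boundary conditions give
$j\ge m$. Also $j\le2m-1$, since otherwise the equation forces all derivatives
to vanish on the hyperplane.

If $L_ku=0$ in $B_1$, then $\exp(ie^{i\pi/(2m)}ks)u(x)$ is annihilated by the
elliptic operator $(-\Delta_x)^m+(-\partial_s^2)^m$. By \cite{MN}, $u$ therefore
extends holomorphically to a fixed complex ball, and
\begin{equation}\label{eq:hol}
 \sup_{z\in\mathbb C^n,\ |z|<c}|u(z)|\le e^{C(1+k)}\|u\|_{B_1}.
\end{equation}
The following consequence is standard; compare \cite[Lemma~5.1]{LTY}.

\begin{lemma}\label{lem:interior}
Let $G$ be open and connected, let $B,B'\Subset G$ be balls and let
$K\subset G$ be compact. If $L_ku=0$ in $G$, $\|u\|_G\le1$ and
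$\|u\|_B\ge e^{-A}$, then
\[
 \|u\|_{B'}\ge e^{-C(1+k+A)},\qquad \HH^d(Z_u\cap K)\le C(1+k+A),
\]
where $C$ depends on $G,B,B',K$.
\end{lemma}

\begin{proof}
By \eqref{eq:hol} and the two-constants theorem, used in each variable along a
finite chain of balls, $\|u\|_B\le e^{C(1+k)}\|u\|_{B'}^\alpha$ for some
$\alpha>0$. This is the first bound. The second follows from the first by a
finite covering and \cite[Proposition~6.7]{DF}. That proposition states that if
$f$ is holomorphic for $|z|<2$ and $\sup|f|\le e^{a}\sup_{B_{1/5}(y)}|f|$ for
all real $|y|<1/10$, with $a\ge1$, then
$\HH^d(\{f=0\}\cap B_{1/20})\le Ca$.
\end{proof}

The boundary conditions enter the Carleman estimate through a Liouville theorem.

\begin{lemma}\label{lem:liouville}
Let $U$ be a flat solution in $\R^n$, of any frequency $k\ge0$. If
$e^{-\eta\cdot x}(1+|x|)^{-p}U\in L^2(\R^n)$ for some $p\ge0$ and some
$\eta\in\R^n$ with $\eta_n<0$, then $U=0$.
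\end{lemma}

\begin{proof}
Write $t=x_n$. By the local estimates, every derivative of
$V=e^{-\eta'\cdot x'}U$ is $O(e^{\eta_nt}(1+|x|)^p)$ for $t\ge0$. Let
$\widehat V(\xi,t)$ be the Fourier transform in $x'$. This function of $t$ and
its derivatives are $O(e^{\eta_nt}(1+t)^p)$ in a space of distributions of fixed
finite order, and
\[
 P(\xi,\partial_t)\widehat V=0,\qquad
 P(\xi,z)=\bigl(z^2-(\xi-i\eta')\cdot(\xi-i\eta')\bigr)^m-(-1)^mk^{2m}.
\]
Since $P$ is even in $z$, at most $m$ of its roots have negative real part.

Fix $\xi_0$ and choose $a\in(\eta_n,0)$ so that no root of $P(\xi_0,\cdot)$ has
real part $a$. Near $\xi_0$ we have $P=P_+P_-$, where the factors are monic in
$z$, have smooth coefficients, and collect the roots with $\re z>a$ and
$\re z<a$ respectively. Thus $\deg P_-\le m$.

Let $\chi$ be a cutoff supported near $\xi_0$ and put
$W=\chi P_-(\xi,\partial_t)\widehat V$. Then $P_+(\xi,\partial_t)W=0$. With
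$M(\xi)$ the companion matrix of $P_+$, the vector
$\mathbf W=(W,\partial_tW,\dots)$ satisfies
$\mathbf W(t)=e^{-sM}\mathbf W(t+s)$. On $\supp\chi$, each $\xi$-derivative of
$e^{-sM}$ is $O(e^{-as})$ as $s\to\infty$. Since $\eta_n<a$, letting
$s\to\infty$ gives $W=0$. So $\chi\widehat V$ solves an ordinary differential
equation of order at most $m$, and its first $m$ Cauchy data vanish. Hence
$\chi\widehat V=0$, and $\xi_0$ was arbitrary.
\end{proof}

\section{The boundary Carleman estimate}\label{sec:car}

Let $\mu\ge0$. A smooth real function $\psi$ is \emph{$\mu$-admissible at}
$x_0$ if, with $\eta=\nabla\psi(x_0)$, there is $b>0$ such that
\begin{equation}\label{eq:adm}
 \psi''(x_0)<bI,\qquad \psi''(x_0)\eta\cdot\eta+b(|\eta|^2+\mu^2)<0.
\end{equation}
This is a form of H\"ormander's pseudoconvexity condition
\cite[Chapter~28]{Hor}. It is open in $\mu$ and implies $\eta\ne0$.

The main example is
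\begin{equation}\label{eq:radial}
 \psi(x)=f(\log r),\qquad r=|x-z|>0,\qquad f'>0>f''.
\end{equation}
Its Hessian has the radial eigenvalue $(f''-f')/r^2$ and the tangential
eigenvalue $f'/r^2$. Taking $b$ slightly larger than the latter shows that
$\psi$ is $0$-admissible.

\begin{theorem}\label{thm:car}
Let $\psi$ be $\mu$-admissible at $0$, with $\partial_n\psi(0)<0$. For every
sufficiently small $r>0$ there are $\tau,N_0,C>0$, depending on $\psi,\mu,r$,
with the following property. If $\Lip g\le\tau$, $|g(0)|\le1$, $N\ge N_0$ and
$k\le\mu N$, then every clamped solution in $B_{4r}$ satisfies
\begin{equation}\label{eq:car}
 \|e^{-N\psi}u\|_{B_r}\le CN^{m+1}\|e^{-N\psi}u\|_{B_{4r}\setminus B_r}.
\end{equation}
\end{theorem}

We use a regularized distance, as in \cite{Lie}. Let $g_s$ be the mollification
of $g$ at scale $s$. For small $\tau\ge\Lip g$, the equation
$x_n=\rho+g_\rho(x')$ defines a smooth function $\rho>0$ on $\Omega_g$. It
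satisfies $|x_n-g(x')-\rho|\le C\tau\rho$ and
\begin{equation}\label{eq:rho}
 |\nabla\rho-e_n|\le C\tau,\qquad
 |\nabla^j\rho|\le C_j\tau\rho^{1-j}\quad(j\ge2).
\end{equation}
Put $t=N\rho$.

\begin{lemma}\label{lem:car}
For $\psi$ as in Theorem~\ref{thm:car} there are $r_1,\tau_1,T,N_1,C>0$ such
that
\[
 \|e^{-N\psi}t^{-m-1}v\|_{\R^n}\le CN^{-2m}\|e^{-N\psi}t^{-1}L_kv\|_{\R^n}
\]
whenever $\Lip g\le\tau_1$, $N\ge N_1$, $k\le\mu N$ and
$v\in C_c^\infty(B_{r_1}\cap\Omega_g\cap\{t>T\})$.
\end{lemma}

\begin{proof}
By the factorization of $L_k$, it suffices to prove, for $s=1,\dots,m$ and
complex $|z|\le\mu^2N^2$,
\begin{equation}\label{eq:second}
 \|e^{-N\psi}t^{-s-1}v\|\le CN^{-2}\|e^{-N\psi}t^{-s}(\Delta+z)v\|.
\end{equation}
Set $\Psi=N\psi+s\log\rho$ and $w=e^{-\Psi}v$. Then
$e^{-\Psi}(\Delta+z)v=Sw+Aw$, where
\[
 S=\Delta+|\nabla\Psi|^2+\re z,\qquad
 A=2\nabla\Psi\cdot\nabla+\Delta\Psi+i\im z
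\]
are symmetric and antisymmetric. Computing $[S,A]$ gives
\begin{equation}\label{eq:comm}
 \|Sw+Aw\|^2\ge\|Sw\|^2+\int\Bigl(-4\Psi''\nabla w\cdot\nabla\bar w
 +\bigl(\Delta^2\Psi-4\Psi''\nabla\Psi\cdot\nabla\Psi\bigr)|w|^2\Bigr).
\end{equation}

By \eqref{eq:adm} and \eqref{eq:rho}, for small $r_1$,
\[
 \Psi''=N\psi''-s\rho^{-2}\nabla\rho\otimes\nabla\rho+s\rho^{-1}\rho''
 \le\beta I,\qquad \beta=Nb+C\tau_1\rho^{-2}.
\]
The vector $\zeta=\nabla\Psi/N=\nabla\psi+(s/t)\nabla\rho$ is close to
$\eta=\nabla\psi(0)$ when $r_1$ is small and $T$ is large. Put $q=N+\rho^{-2}$.
Since $\eta_n\ne0$, for small $\tau_1$ we get
\begin{align*}
 -\Psi''\zeta\cdot\zeta-\beta(|\zeta|^2+\mu^2)
 &=N\bigl[-\psi''\zeta\cdot\zeta-b(|\zeta|^2+\mu^2)\bigr]
   +s\rho^{-2}\bigl[(\zeta\cdot\nabla\rho)^2+O(\tau_1)\bigr]\\
 &\ge cq.
\end{align*}
Integration by parts gives
\[
 \int\beta|\nabla w|^2=-\re(Sw,\beta w)
 +\int\Bigl(\beta(N^2|\zeta|^2+\re z)+\tfrac12\Delta\beta\Bigr)|w|^2.
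\]
Insert these facts in \eqref{eq:comm}, and use
$\|Sw\|^2+4\re(Sw,\beta w)\ge-4\|\beta w\|^2$. The result is
\[
 \|Sw+Aw\|^2\ge\int\bigl(4cN^2q-4\beta^2-2\Delta\beta+\Delta^2\Psi\bigr)|w|^2
 \ge\int(4cN^2-Cq)\,q\,|w|^2.
\]
On the support, $q/N^2\le N^{-1}+T^{-2}$. For large $N_1$ and $T$ the right side
is thus at least $cN^2\|w/\rho\|^2$, which is \eqref{eq:second}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:car}]
Take $4r<\min(1,r_1)$ so small that $\partial_n\psi<0$ on $\overline B_{4r}$,
and increase $T$ so that $T\ge10n$. Define
\[
 I_0=\|e^{-N\psi}(1+t)^{-m-1}u\|_{B_r},\quad
 I_1=\|e^{-N\psi}u\|_{B_r\cap\{t<3T\}},\quad
 I_2=\|e^{-N\psi}u\|_{B_{4r}\setminus B_r}.
\]

\step{Step 1. Reduction to the boundary layer.}
Let $\chi\in C_c^\infty(B_{3r})$ equal one on $B_{2r}$. Let $\chi_1$ vanish near
$[0,T]$ and equal one on $[2T,\infty)$. Apply Lemma~\ref{lem:car} to
$v=\chi\,\chi_1(t)u$. For $N\ge1/r$,
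\[
 N^{-2m}|L_kv|\le C\sum_{j<2m}N^{-j}|\nabla^ju|,
\]
and $L_kv$ is supported where $t\ge T$ and either $t\le2T$ or $|x|\ge2r$. The
ball of radius $1/N$ about such a point lies in $\Omega_g$, and $e^{-N\psi}$
varies on it by a bounded factor. Interior estimates on these balls give
\begin{equation}\label{eq:I0}
 I_0\le C_1(I_1+I_2),
\end{equation}
with $C_1$ independent of $N$ and $g$.

\step{Step 2. The boundary layer.}
Put $p=m+1+n$ and let $\eps>0$. We claim that, for small $\tau$ and large $N_0$,
\begin{equation}\label{eq:layer}
 \|e^{-N\psi}u\|_{B_{5T/N}(y)}
 \le\eps\,\|e^{-N\psi}(1+N|x-y|)^{-p}u\|_{B_{4r}}
 \qquad(y\in\partial\Omega_g\cap B_{2r}).
\end{equation}
Otherwise there are counterexamples with $\Lip g_j\to0$ and $N_j\to\infty$. We
may assume that $\nabla\psi(y_j)\to\eta$, where $\eta_n<0$, and that $k_j/N_j$
converges. Normalize $U_j(x)=c_ju_j(y_j+x/N_j)$ by $\|U_j\|_{B_{5T}}=1$. The
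failure of \eqref{eq:layer} bounds $U_j$ in $L^2$ on every ball. By
Lemma~\ref{lem:compact}, a subsequence converges to a flat solution $U$ in
$\R^n$ with $\|U\|_{B_{5T}}=1$. By Fatou's lemma,
$e^{-\eta\cdot x}(1+|x|)^{-p}U\in L^2$. This contradicts
Lemma~\ref{lem:liouville}.

\step{Step 3. Summation.}
The balls in \eqref{eq:layer} with $Ny'\in\mathbb Z^d$ cover
$B_r\cap\Omega_g\cap\{t<3T\}$. For $x\in\Omega_g$ we have $N|x-y|\ge t(x)/2$, so
\[
 \sum_y(1+N|x-y|)^{-2p}\le C(1+t(x))^{-2m-2}.
\]
Summing the squares of \eqref{eq:layer} gives $I_1\le C\eps(I_0+I_2)$. For small
$\eps$, \eqref{eq:I0} yields $I_0\le CI_2$. Since $1+t\le CN$ on $B_r$, this
proves \eqref{eq:car}.
\end{proof}

We shall use the estimate in a limiting form. Let $\|u_j\|_G$ be bounded and let
$N_j\to\infty$. The \emph{profile} of this sequence is
\[
 \phi(x)=\inf_{r>0}\ \limsup_{j\to\infty}\ N_j^{-1}\log\|u_j\|_{B_r(x)}
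 \in[-\infty,0],\qquad x\in G.
\]
It is upper semicontinuous. For continuous $\psi$, compact $K\subset G$ and open
$O\subset G$,
\begin{equation}\label{eq:profile}
 \limsup_j\frac{\log\|e^{-N_j\psi}u_j\|_K}{N_j}\le\max_K(\phi-\psi),\qquad
 \sup_O(\phi-\psi)\le\limsup_j\frac{\log\|e^{-N_j\psi}u_j\|_O}{N_j}.
\end{equation}
Hence, if \eqref{eq:car} holds for $u_j,N_j$ and all large $j$, then
\begin{equation}\label{eq:shell}
 (\phi-\psi)(0)\le\max_{r\le|x|\le4r}(\phi-\psi).
\end{equation}

\begin{corollary}\label{cor:max}
Suppose that the $u_j$ are clamped solutions with $g_j(0)=0$, $\Lip g_j\to0$ and
$k_j/N_j\to0$. Then $\phi=-\infty$ on $\{x_n<0\}$. Let $\psi$ be $0$-admissible
at $x_0\in G$, and assume $\partial_n\psi(x_0)<0$ if $x_0\in\{x_n=0\}$. Then
$\phi-\psi$ has no finite local maximum at $x_0$.
\end{corollary}

\begin{proof}
The first assertion is clear. Adding $|x-x_0|^4$ to $\psi$ makes a local maximum
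strict, and $\psi$ is $\mu$-admissible for some $\mu>0$. On the hyperplane this
contradicts \eqref{eq:shell}, centered at $x_0$. Above the hyperplane, rotate so
that $\partial_n\psi(x_0)<0$ and use Theorem~\ref{thm:car} with $g\equiv-1$.
\end{proof}

\section{Boundary doubling}\label{sec:dbl}

For a nonzero clamped solution and $x\in\partial\Omega_g$, define the doubling
index
\[
 D(x,r)=\log\frac{\|u\|_{B_{2r}(x)}}{\|u\|_{B_r(x)}}.
\]
The denominator is positive by interior analyticity.

\begin{theorem}[Three balls]\label{thm:three}
Let $z=he_n$ with $h>0$, let $0<r_1<r_2<r_3$, and let
$0<\theta<\log(r_3/r_2)/\log(r_3/r_1)$. There are $\tau,C>0$, depending on these
parameters, such that every clamped solution $u\in L^2(B_{r_3}(z))$ with
$g(0)=0$ and $\Lip g\le\tau$ satisfies
\[
 \|u\|_{B_{r_2}(z)}\le e^{C(1+k)}\,\|u\|_{B_{r_1}(z)}^{\theta}\,
 \|u\|_{B_{r_3}(z)}^{1-\theta}.
\]
\end{theorem}

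\begin{corollary}\label{cor:mono}
For each $\eps>0$ there are $\tau_\eps,C_\eps>0$ such that, if
$\Lip g\le\tau_\eps$, $x\in\partial\Omega_g$ and $u\in L^2(B_{4r}(x))$ is a
nonzero clamped solution, then
\begin{equation}\label{eq:mono}
 D(x,r)\le(1+\eps)D(x,2r)+C_\eps(1+kr).
\end{equation}
Put $R=4n$ and $B^*=B_{1/32}(e_n/16)$. If $g(0)=0$ and $\Lip g$ is small, then
nonzero clamped solutions in $B_{2R}$ satisfy, for some $\theta>0$,
\begin{equation}\label{eq:mass}
 \|u\|_{B_R}\le e^{C(1+k)}\|u\|_{B^*}^\theta\|u\|_{B_{2R}}^{1-\theta},
 \qquad
 \|u\|_{B^*}\ge e^{-C_0(1+k+D(0,R))}\|u\|_{B_{2R}}.
\end{equation}
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Suppose that $u_j$ violates the inequality with $\tau=1/j$ and $C=j$. Normalize
$\|u_j\|_{B_{r_3}(z)}=1$ and define $N_j$ by
$\|u_j\|_{B_{r_2}(z)}=e^{j(1+k_j)-\theta N_j}$. Then
$\theta N_j\ge j(1+k_j)$ and $\|u_j\|_{B_{r_1}(z)}\le e^{-N_j}$. The profile
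therefore satisfies
\[
 \phi\le0\ \text{ in }B_{r_3}(z),\qquad
 \phi\le-1\ \text{ in }B_{r_1}(z),\qquad
 \max_{\overline B_{r_2}(z)}\phi\ge-\theta.
\]
By the restriction on $\theta$, there are $r_1'<r_1$, $r_3'\in(r_2,r_3)$ and a
weight \eqref{eq:radial} that equals $-1$ at radius $r_1'$, equals $0$ at radius
$r_3'$, and is less than $-\theta$ at radius $r_2$. Then $\phi-\psi$ attains a
positive maximum in the interior of the annulus $r_1'\le|x-z|\le r_3'$. Since
$h>0$, we have $\partial_n\psi<0$ on $\{x_n=0\}$. This contradicts
Corollary~\ref{cor:max}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mono}]
Rescale to $x=0$ and $r=1$. Given $\theta<1/2$, use the radii $1-h$, $2+h$,
$4-h$ with $h$ small. This gives
$\|u\|_{B_2}\le e^{C(1+k)}\|u\|_{B_1}^\theta\|u\|_{B_4}^{1-\theta}$, which is
\eqref{eq:mono} with $1+\eps=(1-\theta)/\theta$. For \eqref{eq:mass}, use
$h=1/16$ and the radii $1/32$, $R+1$, $2R-1$.
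\end{proof}

\section{Nodal measure: the upper bound}\label{sec:up}

A \emph{configuration} $X=(g,k,u)$ consists of a graph with $g(0)=0$ and
$\Lip g\le\tau$, a frequency $k$, and a nonzero clamped solution
$u\in L^2(B_{3R})$. The constant $\tau$ will be decreased finitely many times.
With $Q_0=[-\frac12,\frac12]^d$, put
\[
 D(X)=\max_{x'\in Q_0}D\bigl((x',g(x')),R\bigr),\qquad
 W=\{x:x'\in Q_0,\ 0<x_n-g(x')\le1\}.
\]

\begin{proposition}\label{prop:local}
There are $\tau,C>0$ such that every configuration satisfies
\[
 \HH^d(Z_u\cap W)\le C(1+k+D(X)).
\]
\end{proposition}

Let $\DD_l$ be the family of closed dyadic subcubes of $Q_0$ of side
$\ell=2^{-l}$. For $Q\in\DD_l$, let $x_Q$ be the point of the graph above the
center of $Q$. The change of variables $x\mapsto x_Q+\ell x$ produces a
configuration $X_Q$ of frequency $k\ell$. For $l\ge1$ it involves only the
values of $u$ on a compact subset of $B_{2R}$.

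The set $W$ is the union of the bands
$V(Q)=\{x'\in Q,\ \ell/2\le x_n-g(x')\le\ell\}$. Define
\[
 S_J(X)=\sum_{l=0}^J\sum_{Q\in\DD_l}\HH^d(Z_u\cap V(Q)),
\]
with $S_J=0$ for $J<0$. Scaling gives
\begin{equation}\label{eq:rec}
 S_J(X)\le S_{l-1}(X)+\avg_{Q\in\DD_l}S_{J-l}(X_Q),
\end{equation}
where $\avg$ denotes the arithmetic mean. By \eqref{eq:mass} and
Lemma~\ref{lem:interior} with $G=B_{2R}\cap\{x_n>1/64\}$,
\begin{equation}\label{eq:band}
 S_0(X)\le C(1+k+D(X)).
\end{equation}

The first lemma treats large indices. It is the analogue of the first hyperplane
lemma of \cite{LMNN}.

\begin{lemma}\label{lem:drift}
There are $a\in\mathbb N$ and $\tau,K,F_0,\vartheta>0$, with $K\ge1$, such that
$F(X)=D(X)+Kk+1$ satisfies
\[
 \avg_{Q\in\DD_a}F(X_Q)\le(1-\vartheta)F(X)\qquad\text{whenever }F(X)\ge F_0.
\]
\end{lemma}

\begin{proof}
Fix $a>9C_0$, with $C_0$ from \eqref{eq:mass}. We first show that, for suitable
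$\tau$ and $C$, the inequality $D(X)\ge C(1+k)$ implies $D(X_Q)\le D(X)/2$ for
some $Q\in\DD_a$. If not, there are counterexamples $X_j$ with $\Lip g_j\to0$
and $N_j:=D(X_j)\ge j(1+k_j)$. Normalize $\|u_j\|_{B_{2R}}=1$ and let $\phi$ be
the profile. By \eqref{eq:mass}, $\max_{\overline{B^*}}\phi\ge-C_0$.

Above each $Q\in\DD_a$ there is a point $x$ of the graph with
$D(x,2^{-a}R)>N_j/2$. For large $j$, \eqref{eq:mono} gives
$D(x,2^{-i}R)\ge N_j/4$ for $1\le i\le a$. Summing in $i$, we find
$\|u_j\|_{B_{2^{-a}R}(x)}\le e^{-aN_j/4}$. These balls cover a fixed
neighborhood of $Q_0\times\{0\}$, so $\phi\le-a/4$ on $Q_0\times\{0\}$.

Put $z=-e_n/4$ and $\psi=\frac a8(2-|x-z|^{-1})$, a weight of the form
\eqref{eq:radial}. On the cap $\{x_n\ge0,\ |x-z|\le1/2\}$ we have $\psi\ge-a/4$
on the flat face and $\psi=0$ on the spherical face. So $\phi\le\psi$ on the
boundary of the cap, and hence in the cap by Corollary~\ref{cor:max}. On
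$\overline{B^*}$ we have $|x-z|\le11/32$, and therefore $\phi<-a/9<-C_0$. This
is a contradiction.

After decreasing $\tau$, \eqref{eq:mono} also gives
$D(X_Q)\le(1+2^{-ad-2})D(X)+C(1+k)$ for all $Q\in\DD_a$. With
$\vartheta=2^{-ad-3}$, it follows that every configuration satisfies
\[
 \avg_{Q\in\DD_a}D(X_Q)\le(1-2\vartheta)D(X)+C'(1+k)
\]
for some $C'\ge1$. Since $X_Q$ has frequency at most $k/2$, the choice $K=4C'$
gives $\avg F(X_Q)\le(1-2\vartheta)F(X)+C'+1$. Take $F_0=(C'+1)/\vartheta$.
\end{proof}

By \eqref{eq:mono} and \eqref{eq:band},
\begin{equation}\label{eq:crude}
 F(X_Q)\le C_lF(X)\quad(Q\in\DD_l),\qquad S_l(X)\le C_lF(X).
\end{equation}

We turn to bounded indices. For $m\le j\le2m-1$ put $p_j(x)=\max(x_n,0)^j$ and
\[
 E_j(X)=\min_{c\in\R}\|cu-p_j\|_{B_{3R}}.
\]
Given $\eps>0$, call $X$ \emph{$j$-regular} if $k\le\eps$ and $E_j(X)\le\eps$.

\begin{lemma}\label{lem:regular}
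There are $b\in\mathbb N$ and $\eps,\tau,C>0$ such that the following hold for
$m\le j\le2m-1$.
\begin{itemize}
\item[(a)] If $X$ is $j$-regular, then $F(X)\le C$ and $S_{b-1}(X)=0$.
\item[(b)] If $X$ is flat and $j$-regular, and $u$ has order at least $j$, then
$E_j(X_Q)\le\eps/2$ for all $Q\in\DD_b$.
\item[(c)] If $u$ is a flat solution in $B_{2R}$ of order $j$ and frequency $k$,
then some dyadic $Q\ne Q_0$ has $k\ell<\eps$ and $E_j(X_Q)<\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (b), normalize $u$ so that $\|u-p_j\|_{B_{3R}}\le\eps\le1$. Since
$j<2m$, we have $L_k(u-p_j)=k^{2m}p_j$ in $\Omega_g\cap\{x_n>0\}$.

In case (b), $u-p_j$ has zero Dirichlet data. The boundary estimates give
$\|u-p_j\|_{C^{j+1}}\le C\eps$ in the upper half of $B_{2R}$. By the assumption
on the order, $u=p_j(1+h)$ there, with $\|h\|_{C^1}\le C\eps$. Rescale and
divide by $\ell^j(1+h(x_Q))$. For small $\eps$ this gives
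$E_j(X_Q)\le C2^{-b}\eps$, with $C$ independent of $b$ and $\eps$. Fix $b$ so
that $C2^{-b}\le1/2$.

For (a), the bound on $F$ is immediate when $\eps$ is small. If $\tau$ is small
in terms of $b$, the bands of generation less than $b$ lie in
$\{x_n\ge2^{-b-1}\}$. Interior estimates give $|u-p_j|\le C_b\eps$ on them, so
$u>0$ there once $\eps$ is small.

For (c), write $u=p_jh$ with $h$ smooth up to the hyperplane. By analyticity,
$h(y,0)\ne0$ for some $y\in Q_0$. Any sufficiently small cube containing $y$
will do.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
\step{Step 1. Reduction to bounded indices.}
Let $\Lambda(\tau,J)$ be the supremum of $S_J(X)$ over configurations with
$\Lip g\le\tau$ and $F(X)\le F_0$. It is finite by \eqref{eq:crude}. With
$C_*=C_a/\vartheta$,
\begin{equation}\label{eq:Lambda}
 S_{J'}(X)\le C_*F(X)+\Lambda(\tau,J)\qquad(J'\le J).
\end{equation}
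Indeed, this is trivial if $F(X)\le F_0$ or $J'<0$. Otherwise it follows by
induction on $J'$ from \eqref{eq:rec} with $l=a$, \eqref{eq:crude} and
Lemma~\ref{lem:drift}. As $F\ge1$, it remains to find $\tau>0$ with
$\sup_J\Lambda(\tau,J)<\infty$.

\step{Step 2. Extremal sequences.}
Suppose that there is no such $\tau$. Choose $\tau_i\to0$ and $J_i$ with
$\Lambda_i:=\Lambda(\tau_i,J_i)\to\infty$. Call a sequence of configurations
$X_i$, indexed by an infinite set of integers, \emph{extremal} if
\[
 \Lip g_i\le\tau_i,\qquad \sup_iF(X_i)<\infty,\qquad
 S_{J_i}(X_i)/\Lambda_i\to1.
\]
Such sequences exist by the definition of $\Lambda_i$.

If $(X_i)$ is extremal, so is $((X_i)_Q)$ for every fixed $Q\in\DD_l$. Indeed,
in \eqref{eq:rec} the first term on the right is bounded, and by
\eqref{eq:Lambda} each term of the average is at most $\Lambda_i+O(1)$. So each
of these terms is $\Lambda_i(1+o(1))$.

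Along an extremal sequence, $k_i$ is bounded and
$\|u_i\|_{B_{2R}}\le C\|u_i\|_{B_R}$. By Lemma~\ref{lem:compact}, suitable
multiples of the $u_i$ converge along a subsequence to a nonzero flat solution
in $B_{2R}$. Let $j$ be the \emph{least} order of all nonzero limits of extremal
sequences obtained in this way. By Lemma~\ref{lem:regular}(c) and the previous
paragraph, there is an extremal sequence $(X_i)$ of $j$-regular configurations.

\step{Step 3. Descent.}
Suppose that $X$ and all the $X_Q$, $Q\in\DD_b$, are $j$-regular. By
Lemma~\ref{lem:regular}(a) and \eqref{eq:rec}, one of the latter has
$S_{J-b}(X_Q)\ge S_J(X)$. Start from $X_i$ and $J=J_i$, and repeat this step as
long as possible. The process stops, because $S_{J_i}(X_i)>0$ while $S_J=0$ for
$J<0$. It ends at a $j$-regular $Y_i$ with $S_{J_i}(Y_i)\ge S_{J_i}(X_i)$, such
that some $(Y_i)_Q$, $Q\in\DD_b$, is not $j$-regular. Passing to a subsequence,
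we may assume that $Q$ does not depend on $i$.

The sequence $(Y_i)$ is extremal, by Lemma~\ref{lem:regular}(a) and
\eqref{eq:Lambda}. Normalize its solutions to lie within $\eps$ of $p_j$. A
subsequence then converges in $L^2_{\rm loc}(B_{3R})$ to a flat $j$-regular
configuration $Y$. Its order is at least $j$, by the choice of $j$. So
Lemma~\ref{lem:regular}(b) gives $E_j(Y_Q)\le\eps/2$, and $(Y_i)_Q$ is
$j$-regular for large $i$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:global}
There is $\tau_0>0$ with the following property. Let $G$ be open with
$G\cap\Omega$ connected, and let $K\subset G$ be compact. Assume that $\Omega$
is $\tau_0$-flat at each point of $K\cap\partial\Omega$. If an eigenfunction
satisfies $\|u\|_G\le1$ and $\|u\|_K\ge e^{-A}$, then
\[
 \HH^d(Z_u\cap K)\le C(1+k+A),\qquad \|u\|_B\ge e^{-C(1+k+A)}
\]
for each ball $B\Subset G\cap\Omega$. Here $C$ depends on $\Omega,G,K,B$.
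\end{corollary}

\begin{proof}
Cover $K\cap\Omega$ by finitely many interior balls and finitely many rescaled
copies of $W$. Choose the copies so small that the corresponding balls $B_{3R}$
lie in $G$ and in a boundary chart. One member of the cover has norm at least
$ce^{-A}$. By the first inequality in \eqref{eq:mass}, one of finitely many
interior balls has norm at least $e^{-C(1+k+A)}$. Lemma~\ref{lem:interior}
transfers this bound to $B$, to the interior balls of the cover, and to every
copy of $B^*$. Hence $D(X)\le C(1+k+A)$ in each chart. Now apply
Proposition~\ref{prop:local} and Lemma~\ref{lem:interior}.
\end{proof}

Taking $G=\R^n$, $K=\overline\Omega$ and $A=0$ proves \eqref{eq:upper} in
Theorem~\ref{thm:main}, since $k$ is bounded away from zero.

\section{Nodal measure: the lower bound}\label{sec:low}

\begin{proposition}\label{prop:lower}
There is $\tau_0>0$ with the following property. Let $u_j$ be $L^2$-normalized
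eigenfunctions with $k_j\to\infty$, and let $u_j^2\,dx$ converge weakly to a
measure $\nu$. Suppose that $\supp\nu$ contains an interior point of $\Omega$,
or a boundary point at which $\Omega$ is $\tau_0$-flat. Then
$\limsup_jk_j^{-1}\HH^d(Z_{u_j})>0$.
\end{proposition}

This completes the proof of Theorem~\ref{thm:main}. Indeed, a sequence violating
\eqref{eq:lower} has a subsequence with a weak limit $\nu$, and $\nu$ is a
probability measure on $\overline\Omega$.

We need the lower bound of Donnelly and Fefferman in a form that tolerates an
exponentially small perturbation. The next two lemmas follow their method
\cite[Section~5]{DF}.

\begin{lemma}\label{lem:oneD}
Let $\eps,\sigma>0$ and $\kappa\ge\max(1,\sigma)$. Let $f$ be holomorphic for
$|z|<4$, with $|f|\le e^\kappa$ and $\max_{[-1,1]}|f|\ge e^{-\kappa}$. For all
$t\in[-1,1]$ outside a set of measure $\eps$,
\[
 |f(t)|\ge e^{-C\kappa},\qquad
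 |f(t+s)|\le C|f(t)|\quad(-\sigma/\kappa\le s\le\sigma/\kappa),
\]
where $C=C(\eps,\sigma)$.
\end{lemma}

\begin{proof}
By Jensen's formula and the Borel--Carath\'eodory inequality,
$f=e^h\prod_{i\le J}(z-z_i)$ for $|z|<3$, where $J\le C\kappa$ and
$|\re h|+|h'|\le C\kappa$ for $|z|\le2$. Thus
$\int_{-1}^1|\log|f||\le C\kappa$, which gives the first bound. From
$\log|1+w|\le\re w+|w|^2/2$ we get
\[
 \log\frac{|f(t+s)|}{|f(t)|}\le C\sigma+s\,\re\sum_i\frac1{t-z_i}
 +\frac{s^2}2\sum_i\frac1{|t-z_i|^2}.
\]
The real part of the first sum is a multiple of the Hilbert transform of a
measure of mass $J$. By the weak type inequality it is $O(J/\eps)$ off a set of
measure $\eps/4$. Outside the intervals of length $\eps/(4J)$ centered at the
points $\re z_i$, the second sum has integral $O(J^2/\eps)$. So it is
$O(J^2/\eps^2)$ off a set of measure $\eps/2$.
\end{proof}

If $\Delta v+\zeta^2v=0$ near $\overline B_r(x)$, with $\zeta\in\mathbb C$, then
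\begin{equation}\label{eq:mean}
 \frac1{|\partial B_r|}\int_{\partial B_r(x)}v=\mathcal J(\zeta r)v(x),\qquad
 \mathcal J(s)=\frac1{|\mathbb S^{n-1}|}\int_{\mathbb S^{n-1}}
 e^{is\theta_1}\,d\theta.
\end{equation}
The Bessel function $\mathcal J$ changes sign on the positive axis. On each
nonreal ray, $|\mathcal J(s)|\ge c|s|^{-d/2}e^{|\im s|}$ for large $|s|$.

\begin{lemma}\label{lem:stable}
There are $R_1,C_1,c,\kappa_0>0$, depending only on $n$, with the following
property. Let $\kappa\ge\kappa_0$, and let $v,w$ be real and continuous in
$B_{R_1}$, with
\[
 \Delta v+\kappa^2v=0,\quad \|v\|_{B_{R_1}}\le e^{R_1\kappa},\quad
 \|v\|_{B_{1/2}}\ge e^{-\kappa},\quad |w|\le e^{-C_1\kappa}.
\]
Then $\HH^d(\{v+w=0\})\ge c\kappa$.
\end{lemma}

\begin{proof}
By \eqref{eq:hol} and scaling, for large $R_1$ the function $v$ is holomorphic
and bounded by $e^{C\kappa}$ in the polydisc of radius $5$. Fix $\sigma>0$ with
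$\mathcal J(\sigma/2)<0$. Put $f_0=v^2$, and let $f_i(z)$ be the mean of
$f_{i-1}(z+se_i)$ over $-\sigma/\kappa\le s\le\sigma/\kappa$. Each $f_i$ is
holomorphic and bounded by $e^{C\kappa}$ in the polydisc of radius $4$. Its
integral over $I=[-1,1]^n$ is at least $e^{-2\kappa}$.

Let $\eps>0$. Apply the first bound of Lemma~\ref{lem:oneD} to one variable at a
time, starting from a maximum point of $f_i$ on $I$. This gives
$f_i\ge e^{-C_\eps\kappa}$ on $I$ outside a set of measure $\eps$. So the second
bound applies to $f_i$ on all lines parallel to $e_{i+1}$, apart from a family
of measure $\eps$. It gives $f_{i+1}\le C_\eps f_i$ outside a set of measure
$C\eps$. Fixing $\eps$ small, we obtain $E\subset I$ with $|E|\ge1$ and
\[
 |v(x)|\ge e^{-C_2\kappa},\qquad f_n(x)\le Cv(x)^2\qquad(x\in E).
\]

Let $x\in E$. Interior estimates give $|\nabla v|\le C\kappa|v(x)|$ in
$B_{3\sigma/(4\kappa)}(x)$. By \eqref{eq:mean}, there is $y$ with
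$|y-x|=\sigma/(2\kappa)$ and $v(y)/v(x)\le-c$. Hence $v$ has opposite signs, and
modulus at least $c|v(x)|/2$, on two balls of radius $c'/\kappa$ centered at $x$
and $y$. If $C_1=C_2+2$ and $\kappa$ is large, then $v+w$ has the same signs on
these balls. It vanishes on each segment parallel to $y-x$ that joins them, so
\[
 \HH^d\bigl(\{v+w=0\}\cap B_{\sigma/\kappa}(x)\bigr)\ge c\kappa^{-d}.
\]
Integration over $x\in E$ gives
$C\kappa^{-n}\HH^d(\{v+w=0\})\ge c\kappa^{-d}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Put $\gamma=1/(4m)$ and $\delta(x)=\dist(x,\partial\Omega)$. Let $\phi$ be the
profile of $(u_j)$ with $N_j=k_j$. Then $\phi\le0$, and $\phi=0$ on $\supp\nu$.

\step{Step 1. The eigenfunctions cannot decay fast.}
We claim that $\phi+\gamma\delta$ is positive somewhere in $\Omega$. Suppose
instead that $\phi\le-\gamma\delta$ on $\overline\Omega$. Then $\supp\nu$ has no
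interior point, so $\phi$ vanishes at a $\tau_0$-flat boundary point, which we
take as the origin. Dilating the domain multiplies $\phi$ and $\delta$ by the
same factor. We may therefore assume that $\Omega\cap B_1=\Omega_g\cap B_1$,
with $g(0)=0$ and $\Lip g\le\tau_0$. The weight
\[
 \psi=-\frac\gamma2x_n-x_n^2+\frac{\gamma^2}8|x'|^2
\]
is $1$-admissible at $0$, with $b=\gamma^2/3$, and $\partial_n\psi(0)<0$. Fix
$r<\gamma/8$ as in Theorem~\ref{thm:car}. The function $-\gamma x_n-\psi$ is
negative on the compact set $\{x_n\ge0,\ r\le|x|\le4r\}$. For small $\tau_0$,
depending only on $n$ and $m$, it follows that $\phi-\psi<0$ for
$r\le|x|\le4r$. Since $(\phi-\psi)(0)=0$, this contradicts \eqref{eq:shell}.

Consequently $\phi+\gamma\delta$ attains a positive maximum over
$\overline\Omega$ at some $x_*\in\Omega$. With $\phi_*=\phi(x_*)$ and
$\delta_*=\delta(x_*)$,
\begin{equation}\label{eq:star}
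 \phi_*>-\gamma\delta_*,\qquad \phi(x)\le\phi_*+\gamma|x-x_*|.
\end{equation}

\step{Step 2. The Helmholtz part.}
We drop the index $j$ and decompose $u$, as in \cite{KLM} for $m=2$:
\[
 u=\sum_{l=0}^{m-1}v_l,\qquad
 v_l=\frac1m\sum_{q=0}^{m-1}e^{-2\pi ilq/m}(-k^{-2}\Delta)^qu,\qquad
 \Delta v_l+e^{2\pi il/m}k^2v_l=0.
\]
The function $v_0$ is real. Interior estimates give $|v_l|\le Ck^{n/2}$ where
$\delta\ge1/k$. For $l\ne0$, apply \eqref{eq:mean} with $r=3\delta(x)/4$ and
$\zeta=e^{i\pi l/m}k$, so that $\im\zeta\ge2k/m$. For large $k$ this yields
\begin{equation}\label{eq:evan}
 |u-v_0|\le e^{-2\gamma k\delta_*}\qquad\text{in }B_{\delta_*/2}(x_*).
\end{equation}

\step{Step 3. Conclusion.}
Fix $s>0$ with $R_1s\le\delta_*/2$ and $(C_1+2)s\le\gamma\delta_*$. Put
$\kappa=ks$ and
\[
 v(x)=e^{-k\phi_*}v_0(x_*+sx),\qquad w(x)=e^{-k\phi_*}(u-v_0)(x_*+sx).
\]
By \eqref{eq:star} and \eqref{eq:evan},
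$|w|\le e^{-\gamma k\delta_*}\le e^{-(C_1+2)\kappa}$ in $B_{R_1}$. By
\eqref{eq:profile} and \eqref{eq:star}, along a subsequence,
\[
 \|v+w\|_{B_{R_1}}\le e^{(\gamma R_1+o(1))\kappa},\qquad
 \|v+w\|_{B_{1/2}}\ge e^{-o(1)\kappa}.
\]
Lemma~\ref{lem:stable} applies and gives $\HH^d(Z_u)\ge cs^nk$ along this
subsequence.
\end{proof}

\section{Planar domains and sharpness}\label{sec:plane}

In the plane, a one-sided form of Rellich's identity \cite{Rel} shows that
eigenfunctions can concentrate on the boundary only if it has flat arcs.

\begin{lemma}\label{lem:defect}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, and let $u_j$ be
normalized eigenfunctions with $k_j\to\infty$ and $u_j^2\,dx\rightharpoonup\nu$.
Suppose that $\supp\nu\subset\partial\Omega$. Then $\nu$ has no atoms, and for
every $\tau>0$ its support contains a point at which $\Omega$ is $\tau$-flat.
\end{lemma}

\begin{proof}
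We have $\|\nabla^iu_j\|_\Omega\le k_j^i$ for $i\le m$. Along a subsequence, the
measures
\[
 k_j^{-2m}\,\nabla^{m-1}\partial_iu_j\cdot\nabla^{m-1}\partial_lu_j\,dx
\]
converge to the entries of a nonnegative symmetric matrix of measures $\sigma$.
Testing the equation with $fu_j$, for smooth $f$, gives
\begin{equation}\label{eq:equi}
 \int f\bigl(|\nabla^mu_j|^2-k_j^{2m}u_j^2\bigr)=O(k_j^{2m-1}).
\end{equation}
Hence $\operatorname{tr}\sigma=\nu$, and $\sigma$ is supported on the boundary.

Work in a chart in which $\Omega=\{x_2>g(x_1)\}$ and which has positive
$\nu$-measure. Let $f\ge0$ be a test function in the chart, and let
$e=(e_1,e_2)$ satisfy $e_2>|e_1|\Lip g$. For small $t>0$, the diffeomorphism
$\Phi_t(x)=x+tf(x)e$ maps $\Omega$ into itself. So
$u^t=u_j\circ\Phi_t^{-1}\in H^m_0(\Omega)$. For
$q(v)=\int(|\nabla^mv|^2-k_j^{2m}v^2)$, the equation gives $q(u_j)=0$ and
\[
 q(u^t)=q(u^t-u_j)\ge-k_j^{2m}\|u^t-u_j\|^2_\Omega=O(t^2).
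\]
By a change of variables, $q(u^t)$ is smooth in $t$, so its derivative at $0$ is
nonnegative. By \eqref{eq:equi}, this derivative equals
$-2mk_j^{2m}\bigl(\int\nabla f\cdot d(\sigma e)+o(1)\bigr)$ as $j\to\infty$.
Thus $\operatorname{div}(\sigma e)\ge0$. Using two independent vectors $e$, we
see that the divergence $\beta_i$ of the $i$th row of $\sigma$ is a measure.

Identify measures on the graph with their projections on the $x_1$-axis. Testing
the divergence with $f(x_1)$ shows that $\sigma_{i1}=a_i\,dx_1$ with
$a_i'=\beta_i$. So $a_i$ has locally bounded variation. Testing with
$x_2f(x_1)$ gives $\sigma_{i2}=(a_ig)'-ga_i'=a_ig'\,dx_1$. By symmetry
$a_2=a_1g'$, and therefore $\nu=a_1(1+g'^2)\,dx_1$. In particular $\nu$ has no
atoms. Choose a point at which $a_1>0$ and both $a_i$ are continuous. It lies in
$\supp\nu$, and $g'=a_2/a_1$ has arbitrarily small oscillation near it.
\end{proof}

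\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The lower bound follows from Proposition~\ref{prop:lower} and
Lemma~\ref{lem:defect}. For the upper bound, normalize $\|u\|_\Omega=1$. The
tangent has only finitely many jumps exceeding any given size. So $\Omega$ is
$\tau_0$-flat outside a finite set $P\subset\partial\Omega$.

\step{Step 1. Away from the corners.}
There is $r_0>0$ such that every normalized eigenfunction has norm at least
$r_0$ outside the $r_0$-neighborhood of $P$. Otherwise some sequence
concentrates on $P$. By Rellich's theorem its frequencies tend to infinity,
which contradicts Lemma~\ref{lem:defect}. Corollary~\ref{cor:global} now bounds
the nodal length outside any fixed neighborhood of $P$ by $C(1+k)$. It also
gives $\|u\|_B\ge e^{-C(1+k)}$ on each fixed interior ball.

\step{Step 2. Annuli about a corner.}
Let $0\in P$ and $A_r=B_{2r}\setminus B_r$. As $r\to0$, the domains
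$r^{-1}\Omega$ converge to a sector $\Sigma$ of angle $\alpha\in(0,2\pi)$. On
bounded sets, their two sides are graphs over the sides of $\Sigma$ with
Lipschitz constants tending to zero. We claim that, for all small $r$,
\begin{equation}\label{eq:annuli}
 \|u\|_{A_r}\le e^{C(1+k)}\|u\|_{A_{r/2}}^{2/3}\|u\|_\Omega^{1/3}.
\end{equation}
If not, take counterexamples with $C=j$ and $r_j\to0$, and rescale them to
$r=1$. As in the proof of Theorem~\ref{thm:three}, we obtain a profile on
$\overline\Sigma$ with
\[
 \phi\le0,\qquad \phi\le-1\ \text{ for }\tfrac12<|x|<1,\qquad
 \max_{\overline{A_1}}\phi\ge-\tfrac23.
\]
Let $z\in\Sigma$ be the point of the bisector with $|z|=1/8$. Since
$\log(17/6)<\frac13\log(80/3)$, there is a weight \eqref{eq:radial} equal to
$-1$ at radius $3/4$, equal to $0$ at radius $20$, and less than $-2/3$ at
radius $17/8$. Then $\phi-\psi$ has a positive maximum inside the annulus
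$3/4\le|x-z|\le20$, which does not contain the vertex. The component of $z$
along the inward normal of either side is $\frac18\sin(\alpha/2)>0$. So the
inward derivative of $\psi$ is negative on both sides. This contradicts
Corollary~\ref{cor:max}, applied near the maximum point.

\step{Step 3. Summation.}
Fix a small $r_1$ and put $a_i=-\log\|u\|_{A_{2^{-i}r_1}}$. Step~1 gives
$a_0\le C(1+k)$, and \eqref{eq:annuli} gives $a_{i+1}\le\frac32a_i+C(1+k)$.
Hence $a_i\le C(1+k)(3/2)^i$. Rescale the $i$th annulus to unit size and apply
Corollary~\ref{cor:global} with $K=\overline{A_1}$ and
$G=\{1/2<|x|<4\}$. The rescaled domains converge to $\Sigma$, so the covering
and the chains of balls in its proof can be chosen independently of $i$. The
nodal length in $B_{2r_1}$ is therefore at most
\[
 C\sum_{i\ge0}2^{-i}(1+k+a_i)\le C(1+k).\qedhere
\]
\end{proof}

For Theorem~\ref{thm:counter} we attach many thin channels to a smooth domain.
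That clamped plates oscillate in channels and corners is classical; see
\cite{Cof} for corners. The exponents in the next lemma are those of Papkovich
and Fadle.

\begin{lemma}\label{lem:strip}
Let $U\ne0$ be biharmonic in $(-1,1)\times(0,\infty)$ and clamped on the sides
$x=\pm1$, with $\nabla^2U\in L^2$. For all but finitely many $x$, the function
$U(x,\cdot)$ changes sign infinitely often.
\end{lemma}

\begin{proof}
After a translation in $y$, all derivatives of $U$ are bounded on the closed
half-strip. For $\re s<0$, the transform
$\widehat U(x,s)=\int_0^\infty U(x,y)e^{sy}\,dy$ is clamped at $x=\pm1$. It
solves $(\partial_x^2+s^2)^2\widehat U=P(x,s)$, where $P$ is a polynomial in $s$
with smooth coefficients. The homogeneous problem has a nonzero solution only if
$s\ne0$ and $\sin2s=\pm2s$, and no such $s$ is real. By variation of constants
and Cramer's rule, $\widehat U=E(x,s)/E_0(s)$. Here $E(x,\cdot)$ and $E_0$ are
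entire of exponential type, and $E_0$ has no real zeros.

Suppose that $\widehat U$ has no poles. Then each $\widehat U(x,\cdot)$ is
entire of exponential type, by Lindel\"of's theorem on quotients. By the
Paley--Wiener theorem on the line $\re s=-1$, $U(x,\cdot)$ has bounded support.
Analyticity then gives $U=0$. So there is a pole $s_0$. Its leading Laurent
coefficient solves $(\partial_x^2+s_0^2)^2\Phi=0$ and has finitely many zeros.

Let $\Phi(x)\ne0$. Then $\widehat U(x,\cdot)$ is not entire, so its abscissa of
convergence is finite. If $U(x,\cdot)$ were eventually of one sign, this
abscissa would be a real singular point, by Landau's theorem
\cite[Chapter~II, \S5]{Wid}. There is no such point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\step{Step 1. A category argument.}
Let $\mathcal G$ be the set of $2\pi$-periodic $g:\R\to[1,2]$ with modulus
$\omega$. It is complete in the uniform metric. Write $\Omega^g$ for the
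corresponding domain. For an eigenfunction $u$, let $n_u(\theta)$ be the number
of sign changes of $r\mapsto u(re^{i\theta})$ on $(1/2,g(\theta))$, and put
$\mathcal L(u)=\int_0^{2\pi}n_u\,d\theta$. By the coarea inequality,
$\mathcal L(u)\le C\HH^1(Z_u)$.

Let $\mathcal G_M$ consist of those $g$ that admit a normalized eigenfunction
with $\lambda\le M$ and $\mathcal L(u)\le M$. This set is closed. Indeed, if
$g_i\to g$, a subsequence of such eigenfunctions converges weakly in
$H^2(\R^2)$ and locally uniformly in $\Omega^g$. The limit is supported in
$\overline{\Omega^g}$, so a dilation shows that it lies in $H_0^2(\Omega^g)$. It
is a normalized eigenfunction, and $\mathcal L$ is lower semicontinuous by
Fatou's lemma. By Baire's theorem it suffices to show that $\mathcal G_M$ has
empty interior.

Suppose not. After mollifying and averaging with the constant $3/2$, we find a
smooth interior point $g_0$ of $\mathcal G_M$ with $1<g_0<2$ and modulus
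$(1-\eps)\omega$, for some $\eps>0$. Let $h_K$ be $4$-periodic, with
$h_K(s)=K\min\{1,K(1-|s|)_+\}$ for $|s|\le2$. Put
\[
 g_K(\theta)=g_0(\theta)+w\,h_K(\theta/w),\qquad w=w_K,\quad
 \pi/(2w)\in\mathbb N.
\]
Since $\omega(t)/t\to\infty$, we can choose $w_K$ so small that $Kw\to0$ and
$\min(K^2t,Kw)\le\eps\omega(t)$ for all $t$. Then $g_K\in\mathcal G_M$ for large
$K$. Let $u_K$ be corresponding eigenfunctions on $\Omega_K=\Omega^{g_K}$. Along
a subsequence they converge in $L^2$ to an eigenfunction $u$ of
$\Omega_0=\Omega^{g_0}$.

\step{Step 2. Energy in the channels.}
Let $z_K\in H^2_0(\Omega_0)$ solve $\Delta^2z_K=\lambda_Ku_K$ in $\Omega_0$.
Then $z_K\to u$ in $H^4(\Omega_0)$, and hence in $C^2(\overline\Omega_0)$. For
$e=u_K-z_K\in H^2_0(\Omega_K)$, Green's formula gives
\[
 \int|\nabla^2e|^2=\lambda_K\int_{\Omega_K\setminus\Omega_0}u_Ke
 -\int_{\partial\Omega_0}\bigl(\Delta z_K\,\partial_{\mathbf n}e
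 -e\,\partial_{\mathbf n}\Delta z_K\bigr),
\]
where $\mathbf n$ is the outward normal. Outside $\Omega_0$, any
$f\in H_0^1(\Omega_K)$ vanishes in the gaps between the channels. Poincar\'e's
inequality across the channels and the trace inequality give
\[
 \|f\|_{\Omega_K\setminus\Omega_0}\le Cw\|\nabla f\|,\qquad
 \|f\|_{L^2(\partial\Omega_0)}\le Cw^{1/2}\|\nabla f\|,
\]
with $C$ independent of $K$. Taking $f=e$ and $f=\nabla e$, we get
$\int|\nabla^2e|^2\le Cw$.

\step{Step 3. Blow-up in one channel.}
By Rellich's identity \cite{Rel},
$\int_{\partial\Omega_0}|\Delta u|^2\,x\cdot\mathbf n=4\lambda>0$. So, for large
$K$, we have $|\Delta z_K|\ge c$ in a fixed neighborhood in $\overline\Omega_0$
of a boundary arc. This arc contains at least $c/w$ points $p_i$ with polar
angles $\theta_i\in4w\mathbb Z$. For $L\ge10$, put
\[
 G_i=B_{Lw}(p_i)\cup\{|\theta-\theta_i|<2w,\ r>g_0(\theta)\},\qquad
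 B^i=B_{Lw/4}\bigl(p_i-\tfrac12Lw\,\mathbf n(p_i)\bigr).
\]
The sets $G_i$ overlap at most $CL$ times. So
$\int_{G_i}|\nabla^2e|^2\le CLw^2$ for at least half of the indices, whereas
$\int_{B^i}|\Delta z_K|^2\ge cL^2w^2$. Fix $L$ large. For these indices,
\[
 \|\Delta u_K\|_{B^i}\ge w,\qquad \|\nabla^2u_K\|_{G_i}\le Cw.
\]
Since $\mathcal L(u_K)\le M$, one of them also satisfies
$\int_{-1}^1n_{u_K}(\theta_i+ws)\,ds\le C$.

For this index put $U_K(x)=w^{-2}u_K(p_i+wx)$. These functions vanish between
the channels, so Poincar\'e's inequality bounds them locally in $H^2$ on the
rescaled sets $G_i$. A subsequence converges to a function $U$ that is
biharmonic on a connected open set, the union of a half-disc and a half-strip.
It is clamped on the sides of the half-strip, and $\nabla^2U$ is square
integrable there. The lower bound on $B^i$ shows that $U\ne0$ in the half-disc,
hence also in the half-strip. By Fatou's lemma, $U$ has finitely many sign
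changes on almost every line along the half-strip. This contradicts
Lemma~\ref{lem:strip}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, Estimates near the boundary
for solutions of elliptic partial differential equations satisfying general
boundary conditions I, \emph{Comm. Pure Appl. Math.} 12 (1959), 623--727.

\bibitem{CZ} Y. Cai and J. Zhuge, The sharp estimate of nodal sets for Dirichlet
Laplace eigenfunctions in polytopes, arXiv:2403.00279.

\bibitem{Cof} C. V. Coffman, On the structure of solutions to
$\Delta^2u=\lambda u$ which satisfy the clamped plate conditions on a right
angle, \emph{SIAM J. Math. Anal.} 13 (1982), 746--757.

\bibitem{DF} H. Donnelly and C. Fefferman, Nodal sets of eigenfunctions on
Riemannian manifolds, \emph{Invent. Math.} 93 (1988), 161--183.

\bibitem{EG} A. Enciso and J. Greilhuber, Non-density of nodal lines in the
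clamped plate problem, arXiv:2512.08030.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators IV}, Springer, 1985.

\bibitem{Kuk} I. Kukavica, Nodal volumes for eigenfunctions of analytic regular
elliptic problems, \emph{J. Anal. Math.} 67 (1995), 269--280.

\bibitem{KLM} O. Kuperman, Z. Lin and D. Mangoubi, A vibrating clamped plate
resembles a vibrating membrane at high frequency, arXiv:2608.07872.

\bibitem{LRR} J. Le Rousseau and L. Robbiano, Spectral inequality and resolvent
estimate for the bi-Laplace operator, arXiv:1509.02098.

\bibitem{Lie} G. M. Lieberman, Regularized distance and its applications,
\emph{Pacific J. Math.} 117 (1985), 329--352.

\bibitem{LZ} F. Lin and J. Zhu, Upper bounds of nodal sets for eigenfunctions of
eigenvalue problems, arXiv:2005.04079.

\bibitem{LT} H. Liu and L. Tian, A sharp nodal measure bound for the mixed
clamped--Navier biharmonic eigenvalue problem in dimensions $n\ge2$,
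arXiv:2611.25710.

\bibitem{LTY} H. Liu, L. Tian and X. Yang, Sharp bounds for the nodal measure of
clamped plate eigenfunctions in smooth domains, arXiv:2611.21193.

\bibitem{LogU} A. Logunov, Nodal sets of Laplace eigenfunctions: polynomial upper
estimates of the Hausdorff measure, \emph{Ann. of Math.} 187 (2018), 221--239.

\bibitem{LogL} A. Logunov, Nodal sets of Laplace eigenfunctions: proof of
Nadirashvili's conjecture and of the lower bound in Yau's conjecture,
\emph{Ann. of Math.} 187 (2018), 241--262.

\bibitem{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili and F. Nazarov, The
sharp upper bound for the area of the nodal sets of Dirichlet Laplace
eigenfunctions, \emph{Geom. Funct. Anal.} 31 (2021), 1219--1244.

\bibitem{MRV} A. Morassi, E. Rosset and S. Vessella, Doubling inequality at the
boundary for the Kirchhoff--Love plate's equation with Dirichlet conditions,
\emph{Le Matematiche} 75 (2020), 27--55.

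\bibitem{MN} C. B. Morrey and L. Nirenberg, On the analyticity of the solutions
of linear elliptic systems of partial differential equations, \emph{Comm. Pure
Appl. Math.} 10 (1957), 271--290.

\bibitem{OAI} OpenAI, Smooth counterexamples to Yau's nodal upper bound in
dimensions three and four, preprint, 2026.

\bibitem{Rel} F. Rellich, Darstellung der Eigenwerte von
$\Delta u+\lambda u=0$ durch ein Randintegral, \emph{Math. Z.} 46 (1940),
635--636.

\bibitem{TY} L. Tian and X. Yang, Measure upper bounds for nodal sets of
eigenfunctions of the bi-harmonic operator, arXiv:1709.00153.

\bibitem{Wid} D. V. Widder, \emph{The Laplace Transform}, Princeton University
Press, 1941.

\bibitem{ZZ} J. Zhu and J. Zhuge, Nodal sets of Dirichlet eigenfunctions in
quasiconvex Lipschitz domains, arXiv:2303.02046.

\end{thebibliography}
\end{document}
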